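\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\si}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\D}{\nabla}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
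\allowdisplaybreaks

\title[Free boundary for the fractional porous medium flow]{Schauder type estimates and smoothness of the free boundary for the porous medium equation with fractional pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the degenerate parabolic equation $\partial_tu=\div(u\D(-\Delta)^{-s}u)$ for all $0<s<1$ and in all dimensions. We establish Schauder type estimates of every order at the free boundary, and prove that the free boundary of any compactly supported H\"older continuous solution is $C^\infty$ in space and time after a finite time. From then on, $u^{1/(1-s)}$ is strictly concave and smooth up to the free boundary. Although the equation has no comparison principle in general, we show that the Barenblatt solutions are upper barriers for all solutions. This also gives a rate of convergence to the Barenblatt solution in every dimension.
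\end{abstract}

\maketitle

\section{Introduction}

\subsection{The porous medium equation with fractional pressure}

Let $n\ge1$, $0<s<1$ and $\si=1-s$. We consider nonnegative solutions of
\begin{equation}\label{eq:pde}
\partial_tu+\div(u\,K*u)=0\quad\text{in }\R^n\times(0,\infty),\qquad K(x)=\frac{x}{|x|^{n+2\si}},
\end{equation}
where the convolution is a principal value if $\si\ge1/2$. We have $\div K*w=c_*(-\Delta)^\si w$ for a constant $c_*>0$. Thus, up to the unit of time, \eqref{eq:pde} is the equation
$$
\partial_tu=\div(u\D p),\qquad p=(-\Delta)^{-s}u,
$$
of Caffarelli and V\'azquez \cite{CV11a}. It describes a gas in a porous medium with a long-range pressure and, for $n=1$, a density of dislocations \cite{BKM10}. For a Lipschitz vector field $Y$, put
$$
\cB_Y(f,g):=\frac12\iint(Y(x)-Y(y))\cdot K(x-y)f(x)g(y)\,dx\,dy.
$$
This is the symmetrized form of $\int fY\cdot K*f$ when $f=g$, and its kernel is locally integrable.

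\begin{definition}\label{def:sol}
A function $u\ge0$ is a \emph{solution} of \eqref{eq:pde} if it is H\"older continuous with bounded support in $\R^n\times[t_1,t_2]$ whenever $0<t_1<t_2<\infty$, and
\begin{equation}\label{eq:weak}
\frac d{dt}\int u\zeta\,dx=\cB_{\D\zeta}(u,u)\quad\text{for every }\zeta\in C_c^\infty(\R^n).
\end{equation}
\end{definition}

The weak solutions constructed in \cite{CV11a} from bounded, compactly supported data belong to this class. They propagate with finite speed by \cite{CV11a}, and they are H\"older continuous by \cite{CSV13,CV15}. The mass $M=\int u\,dx$ is conserved. We write
$$
v:=u^{1/\si},\qquad\Omega_t:=\{u(\cdot,t)>0\},
$$
and call $\partial\{u>0\}$ the \emph{free boundary}.

By Getoor's identity \cite{Get61}, $K*(1-|x|^2)_+^\si=c_0x$ in the unit ball, with $c_0>0$. This leads to the Barenblatt solutions \cite{BIK15,CV11b}
\begin{equation}\label{eq:bar}
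U_H:=(\phi_H)_+^\si,\qquad\phi_H(x,t):=Ht^{-\theta}-a(t)|x|^2,\qquad H>0,
\end{equation}
where $\theta=\frac n{\si(n+2\si)}$ and $a(t)=(c_0(n+2\si)t)^{-1/\si}$. The mass of $U_H$ is a constant multiple of $H^{n/2+\si}$. We denote by $H_M$ the value for which it equals $M$.

\subsection{Regularity of the free boundary}

There is by now an extensive Schauder theory for parabolic equations whose coefficients degenerate like a power of the distance to the boundary. Dong and Jeon \cite{DJ25} obtained estimates of every order under the conormal boundary condition, even for systems with partially DMO coefficients. They list the porous medium equation and fractional diffusion among the motivations for this theory.

For the porous medium equation, which is the case $s=0$, the resulting picture is well known. The free boundary of a compactly supported solution is eventually Lipschitz \cite{CVW87}, then $C^{1,\alpha}$ \cite{CW90}, and in fact smooth \cite{Koc99,KKV18}; see \cite{DH98} for short times. Moreover, the pressure eventually becomes concave \cite{LV03}.

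For $s>0$ much less is known; see the survey \cite{Vaz17}. Solutions converge to the Barenblatt solution \cite{CV11b}, with a rate if $n=1$ \cite{CHSV15}. The case $n=1$, $s=1/2$ is explicitly solvable by free probability \cite{Bia97}. Apart from that case, we know of no result showing that the free boundary of a general solution becomes regular, and of no rate of convergence for $n\ge2$. The methods used for $s=0$ meet serious obstacles. The comparison principle fails \cite{CV11a}, uniqueness of weak solutions is not known for $n\ge2$, and at the free boundary the drift is stronger than the diffusion.

\subsection{Main results}

Our first result shows that comparison does hold if the upper solution is a Barenblatt solution. For a solution $u$, let
$$
H(t):=\min\{H:\ u(\cdot,t)\le U_H(\cdot,t)\}\ge H_M.
$$

\begin{theorem}[Comparison with the Barenblatt solutions]\label{thm:comp}
There is $\kappa=\kappa(n,s)>0$ such that, for every solution $u$ of mass $M>0$, the function $t^\kappa(H(t)-H_M)$ is nonincreasing. In particular, the inequality $u\le U_H$ is preserved in time, and $\|u(\cdot,t)-U_{H_M}(\cdot,t)\|_{L^1}=O(t^{-\kappa})$ as $t\to\infty$.
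\end{theorem}

The next theorem is the central result of the paper.

\begin{theorem}[Smoothness of the free boundary]\label{thm:main}
There is $\e_*=\e_*(n,s)>0$ with the following property. Let $u$ be a solution of mass $M>0$, and suppose that $H(t_1)\le(1+\e_*)H_M$. By Theorem~\ref{thm:comp}, this is true for every large $t_1$. Then, for $t>2t_1$:
\begin{enumerate}
\item the free boundary is a $C^\infty$ hypersurface in space-time, and $v=u^{1/(1-s)}$ is $C^\infty$ in $(x,t)$ up to the free boundary;
\item $\Omega_t$ is convex, $D_x^2v<0$ in $\overline{\Omega_t}$, and $\D v\ne0$ on $\partial\Omega_t$;
\item for every $m$, the function $t^\theta v(t^{1/(n+2\si)}x,t)-\phi_{H_M}(x,1)$ has $C^m$ norm at most $C_mt^{-\kappa/2}$ on the rescaled support $t^{-1/(n+2\si)}\overline{\Omega_t}$.
\end{enumerate}
\end{theorem}

Thus $u(\cdot,t)$ eventually belongs to $C^{1-s}(\R^n)$, and to no better H\"older class. Nothing is assumed about the shape of the initial support or the nondegeneracy of the data. Some delay is unavoidable, since the support may start with several components. We do not address the earlier times, uniqueness, or the best value of $\kappa$.

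The proofs start from the observation that \eqref{eq:pde} can be written as
\begin{equation}\label{eq:v}
\partial_tv(x)=\text{f.p.}\int\frac{2v(x)+\D v(x)\cdot(y-x)}{|x-y|^{n+2\si}}\,u(y)\,dy,
\end{equation}
where f.p. denotes the finite part. If a \emph{concave} function $\Psi$ touches $v$ from above at $x$, the numerator is at least $\Psi(x)+\Psi(y)$. The kernel is then nonnegative wherever $u(y)$ and $\Psi_+^\si(y)$ can differ. Barriers for \eqref{eq:pde} were used in \cite{CV11a,Imb16} to bound the speed of propagation, but this sign seems to have gone unnoticed.

The observation gives no lower barriers. We therefore use a one-sided notion of flatness: $v$ lies below a polynomial, and little mass is missing. We show that this flatness improves to any order. The compactness scheme is in the spirit of \cite{Sav07,DS11}, and it is carried out in a frame moving with the flow, as in \cite{CSV13}. At a flat free boundary the linearized operator is a multiple of
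$$
\zeta\longmapsto-(-\Delta)^{-s}\div\big((x_n)_+^\si\D\zeta\big).
$$
This is a degenerate operator with the conormal condition, like those in \cite{DJ25}, followed by a Riesz potential. We prove a Liouville theorem of every order for it.

\subsection{Notation and structure of the paper}

We fix a radial function $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$, and set $\chi_R=\chi(\cdot/R)$. The symbol $\phi_+^{-s}$ means $\phi^{-s}$ where $\phi>0$ and zero elsewhere. For a vector field $Y$ we write $K*Y=\sum_iK_i*Y_i$. The derivatives $\D$ and $D^m$ are taken in $x$. We write $a\simeq b$ if $C^{-1}a\le b\le Ca$.

Equation \eqref{eq:pde} is invariant under
\begin{equation}\label{eq:scale}
u\longmapsto h^{-\si}u(rx,r^{2\si}h^{-\si}t),\qquad r,h>0.
\end{equation}
If $X(t)$ is a $C^1$ curve, then $u(x+X(t),t)$ satisfies \eqref{eq:pde} with $K*u$ replaced by $K*u-V$, where $V=\dot X$. We call it a \emph{solution with drift $V$}.

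Section~\ref{sec:prel} contains preliminary lemmas. Theorem~\ref{thm:comp} is proved in Section~\ref{sec:comp}, and the Liouville theorem in Section~\ref{sec:liou}. In Section~\ref{sec:schauder} we obtain the Schauder type estimates, from which Theorem~\ref{thm:main} is derived in Section~\ref{sec:HO}. Appendix~\ref{app} deals with weak solutions in their positivity set.

\section{Preliminary lemmas}\label{sec:prel}

Convolution with $K$ is a homogeneous Fourier multiplier of order $2\si-1$. Hence, for compactly supported $w$,
\begin{equation}\label{eq:Cs}
[K*w]_{C^s(\R^n)}\le C[w]_{C^\si(\R^n)}.
\end{equation}
Much more is true on one side of a smooth boundary. The next lemma is an instance of H\"ormander's transmission property; see \cite{Gru15}. We include a proof because we need the dependence on the kernel.

\begin{lemma}\label{lem:trans}
Let $\phi\in C^\infty(\overline{B_2})$ satisfy $|\phi|+|\D\phi|\ge c>0$. Let $\mathsf k(x,y,z)$ be smooth for $z\ne0$, odd and homogeneous of degree $1-n-2\si$ in $z$, and zero for $|y|\ge1$. Then
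$$
T(x):=\pv\int\mathsf k(x,y,x-y)\phi_+^\si(y)\,dy
$$
is smooth in $B_1\cap\{\phi>0\}$ up to $\{\phi=0\}$. Its $C^m$ norm there is at most $C\|\mathsf k\|_{C^{m'}(\{|z|=1\})}$, where $m'$ depends only on $m$ and $n$, and $C$ depends on $\phi$ only through $c$ and finitely many derivatives.
\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $x$ and $y$ lie in a small ball in which $\phi$ is either bounded away from zero or a coordinate function. A smooth change of variables preserves the class of kernels and, by oddness, the principal value. So we may replace $\phi_+^\si(y)$ by $w(y_n)$, where $w(\tau)=1$ or $w(\tau)=\tau_+^\si$.

Insert the factor $\chi(x-y)=1$, and expand $\mathsf k(x,y,z)$ in $y$ around $x$ to high order. The remainder gives a kernel of class $C^m$. Every other term has the form $W(x,x_n)$, where
$$
W(x,\tau)=\pv\int\chi(z)a(x,z)w(\tau-z_n)\,dz
$$
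and $a$ is homogeneous of degree $j+1-n-2\si$ and of parity $(-1)^{j+1}$ in $z$, for some $j\ge0$. Derivatives in $x$ preserve this form, so only $w=\tau_+^\si$ needs attention.

The distribution $\partial_{z_n}^{j+1}a$ is even and homogeneous of degree $-n-2\si$. It is therefore of the form $\varphi\mapsto\pv\int a_1(z)(\varphi(z)-\varphi(0))\,dz$ with $a_1$ even. In polar coordinates, the identity $(-\partial_\tau^2)^\si\tau_+^\si=0$ for $\tau>0$ shows that it annihilates $w(\tau-z_n)$. Consequently
$$
\partial_\tau^{j+1}W=\int\partial_{z_n}^{j+1}\big((\chi-1)a\big)\,w(\tau-z_n)\,dz\qquad\text{for }\tau>0.
$$
The last kernel is smooth and, together with its derivatives, is $O(|z|^{-n-2\si})$ at infinity. Hence all derivatives of $W$ are bounded for $0<\tau\le1$.
\end{proof}

For $a\in\R$ and $p\in\R^n$, set $I[a,p;w]:=-p\cdot K*w-\si^{-1}a\div K*w$. Since $\div K=-2\si|z|^{-n-2\si}$ away from the origin, we have for every $\vr>0$
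\begin{equation}\label{eq:I}
\begin{split}
I[a,p;w](x)={}&\pv\int_{B_\vr}\frac{2a+p\cdot z}{|z|^{n+2\si}}\big(w(x+z)-w(x)\big)\,dz\\
&+\int_{B_\vr^c}\frac{2a+p\cdot z}{|z|^{n+2\si}}\,w(x+z)\,dz-2a\,w(x)\int_{B_\vr^c}\frac{dz}{|z|^{n+2\si}}.
\end{split}
\end{equation}
Formally, \eqref{eq:pde} reads $\partial_tu=I[\si u,\D u;u]$, or $\partial_tv=I[v,\D v;u]$. The latter is \eqref{eq:v}. The following lemma, proved in Appendix~\ref{app}, justifies this at touching points. All test functions are $C^2$ in $x$ and $C^1$ in $t$.

\begin{lemma}\label{lem:visc}
Let $u$ be a solution with drift $V$. Suppose that $u\le w$ in $\overline{B_\vr(x_0)}\times[t',t_0]$ for some $t'<t_0$, that $u=w>0$ at $(x_0,t_0)$, and that $\vr|\D w|<2\si w$ at this point. Then, at $(x_0,t_0)$,
$$
\partial_tw-V\cdot\D w\le I\big[\si w,\D w;\ w1_{B_\vr(x_0)}+u1_{B_\vr(x_0)^c}\big].
$$
\end{lemma}

We now allow the touching to occur at the free boundary. Given $u$, $V$, $R$ and a function $\Psi$, define
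\begin{equation}\label{eq:N}
\begin{gathered}
G:=\chi_R\Psi_+^\si+(1-\chi_R)u,\qquad b:=K*G,\\
\cN_R[\Psi]:=-(b-V)\cdot\D\Psi-\si^{-1}\Psi\div b\quad\text{in }\overline{B_{R/4}}\cap\{\Psi\ge0\}.
\end{gathered}
\end{equation}
The last term is understood as zero where $\Psi=0$.

\begin{lemma}\label{lem:touch}
Let $u$ be a solution with drift $V$, let $Q=\overline{B_R}\times[t_1,t_2]$, and let $\Psi$ be concave in $x$ in $Q$. Suppose that the supremum of $v-\Psi$ over $Q\cap\{u>0\}$ is zero, and that $v-\Psi\le-c<0$ at the points of this set with $t=t_1$ or $|x|\ge R/4$. Then there is $(x_0,t_0)\in Q$ with $|x_0|\le R/4$ and $\Psi(x_0,t_0)\ge0$ at which
\begin{equation}\label{eq:touch}
\int\Gamma(y)\,\chi_R(y)\,(\Psi_+^\si-u)(y,t_0)\,dy\le\cN_R[\Psi]-\partial_t\Psi.
\end{equation}
Here
$$
\Gamma(y):=\frac{2\Psi(x_0,t_0)+\D\Psi(x_0,t_0)\cdot(y-x_0)}{|y-x_0|^{n+2\si}}\ge\frac{\Psi(x_0,t_0)+\Psi(y,t_0)}{|y-x_0|^{n+2\si}}\quad\text{in }B_R,
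$$
so the integrand in \eqref{eq:touch} is nonnegative.
\end{lemma}

\begin{proof}
For $\eta>0$ let $\beta_\eta(\tau)=(\eta\log(1+e^{\tau/\eta}))^\si\ge\tau_+^\si$. On $\{u>0\}$ we have $\beta_\eta^{-1}(u)\le v$, and $\beta_\eta^{-1}(u)\to v$ as $\eta\to0$. Moreover, $\beta_\eta^{-1}(u)\to-\infty$ as $u\to0$. Hence $\beta_\eta^{-1}(u)-\Psi$ attains its maximum $m_\eta$ over $Q\cap\{u>0\}$ at some $(x_\eta,t_\eta)$, and $m_\eta\to0$. It follows that $v-\Psi\to0$ at these points, so $t_\eta>t_1$ and $|x_\eta|<R/4$ for small $\eta$. Along a subsequence they converge to a point $(x_0,t_0)$ at which $v=\Psi$.

Suppose that $u(x_0,t_0)>0$. Then $t_0>t_1$, and Lemma~\ref{lem:visc} applies to $w=\Psi^\si$ for all small $\vr$. After division by $\si\Psi^{\si-1}$, it gives \eqref{eq:touch} with the integral taken over $B_\vr(x_0)^c$. We then let $\vr\to0$.

Suppose that $u(x_0,t_0)=0$. Put $\tau_\eta=\Psi(x_\eta,t_\eta)+m_\eta$ and $d=\eta+(\tau_\eta)_+$, so that $d\to0$. We have
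$$
a_\eta:=\si\beta_\eta(\tau_\eta)/\beta_\eta'(\tau_\eta)\simeq d.
$$
The function $w=\beta_\eta(\Psi+m_\eta)$ touches $u$ from above at $(x_\eta,t_\eta)$. For $\vr=c'd$ with $c'$ small, it satisfies $|D^iw|\le Cd^{\si-i}$ in $B_\vr(x_\eta)$ for $i\le2$, and $w\le C|x-x_\eta|^\si$ in $B_R\setminus B_\vr(x_\eta)$. Apply Lemma~\ref{lem:visc}, divide by $\beta_\eta'(\tau_\eta)$, and use \eqref{eq:I}. At $(x_\eta,t_\eta)$ we obtain
$$
\partial_t\Psi-V\cdot\D\Psi\le Cd^{1-\si}+\int_{B_\vr^c}\frac{2a_\eta+\D\Psi\cdot z}{|z|^{n+2\si}}\,u(x_\eta+z,t_\eta)\,dz.
$$
Near the origin the integrand is bounded by $C|z|^{1-n-\si}$. By dominated convergence, $\partial_t\Psi-V\cdot\D\Psi\le\int\Gamma u$ at $(x_0,t_0)$. Since $\int\Gamma G=-b\cdot\D\Psi$ there, this is \eqref{eq:touch}.
\end{proof}

\section{Comparison with the Barenblatt solutions}\label{sec:comp}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
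Fix $0<t_1<t_2$ and $H_1>H(t_1)$, and let
$$
\bar H(t)=H_M+(H_1-H_M)(t_1/t)^\kappa.
$$
It suffices to prove that $H\le\bar H$ in $[t_1,t_2]$. Suppose not. Then the supremum $m$ of $t^\theta(v-\phi_{\bar H(t)})$ over $\{u>0,\ t_1\le t\le t_2\}$ is positive, and it is finite because the support is bounded.

Apply Lemma~\ref{lem:touch} to $\Psi=\phi_{\bar H(t)+m}$, with $R$ so large that the supports of $u$ and $\Psi_+$ lie in $B_{R/8}$. Then $G=\Psi_+^\si$. Since each $U_H$ is a solution,
$$
\cN_R[\Psi]-\partial_t\Psi=-t^{-\theta}\bar H'=\kappa\,t^{-1-\theta}(\bar H-H_M).
$$

Write $\Psi(\cdot,t_0)=a(\rho^2-|x|^2)$. Then
$$
\Gamma(y)=2a\,\frac{\rho^2-x_0\cdot y}{|y-x_0|^{n+2\si}}.
$$
For $|x_0|,|y|\le\rho$ we have $\rho^2-x_0\cdot y\ge\frac12|y-x_0|^2$, and also $\rho^2-x_0y\ge\rho|y-x_0|$ if $n=1$. In every dimension, therefore, $\Gamma\ge c\,a\rho^{2-n-2\si}$ in $B_\rho$.

The mass of $\Psi_+^\si$ is $M'=c\,a^\si\rho^{n+2\si}$, and $M/M'=(H_M/(\bar H+m))^{n/2+\si}$. Also $a^\si=c/t_0$ and $a\rho^2=t_0^{-\theta}(\bar H+m)$. Hence the left-hand side of \eqref{eq:touch} is at least
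$$
c\,a^{1+\si}\rho^2\,(1-M/M')\ge c_1t_0^{-1-\theta}(\bar H+m-H_M),\qquad c_1=c_1(n,s)>0.
$$
This is a contradiction if $\kappa=c_1$. The $L^1$ estimate follows because $u$ and $U_{H_M}$ have the same mass and both lie below $U_{H(t)}$.
\end{proof}

\section{A Liouville theorem}\label{sec:liou}

Let $\ell$ be an affine function which is positive somewhere. For a Schwartz function $\zeta$, define
$$
\cA\zeta:=K*(\ell_+^\si\D\zeta).
$$
Suppose that $\int\ell_+^{-s}q\zeta=0$ for all polynomials $q$ of degree at most $d$. An integration by parts shows that the moments of $\ell_+^\si\D\zeta$ vanish up to order $d$. Expanding $K$, and using \eqref{eq:Cs} locally, we get
\begin{equation}\label{eq:decay}
|\cA\zeta(x)|\le C_\zeta(1+|x|)^{-n-2\si-d},
\end{equation}
where $C_\zeta$ is a Schwartz seminorm of $\zeta$. Let $\cS_0$ be the space of Schwartz functions on $\{\ell\ge0\}$ for which this holds for every $d$.

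\begin{proposition}\label{prop:liou}
Let $f(t)$, $t\le0$, be a weakly continuous family of signed measures on $\{\ell\ge0\}$. Suppose that $|f(t)|(B_R)\le CR^d$ for all $R\ge1$ and $t\le0$, for some $C$ and $d$, and that
$$
\frac d{dt}\pair{f,\zeta}=-\pair{f,\cA\zeta}\quad\text{for every }\zeta\in\cS_0.
$$
Then $f(t)=q_t\,\ell_+^{-s}\,dx$ with a polynomial $q_t$, for each $t$.
\end{proposition}

\begin{proof}
We use one device repeatedly. Suppose that $\zeta[a]\in\cS_0$ depends linearly and continuously on a test function $a$. Suppose also that
$$
\pair{f,\cA\zeta[a]}=\pair{f,\zeta[\omega a]}\quad\text{for all }a,
$$
where $\omega>0$ is smooth. Then $\pair{f(t),\zeta[e^{(t-t_0)\omega}a]}$ is constant in $t$ and tends to zero as $t\to-\infty$. Hence $\pair{f(t_0),\zeta[a]}=0$.

If $\ell$ is constant, then $\cA$ is a positive multiple of $(-\Delta)^\si$. Taking $\zeta[a]=\check a$ with $a\in C_c^\infty(\R^n\setminus\{0\})$, we see that $f(t)$ is a polynomial. Otherwise we may assume that $\ell=x_n$. Then $\cA=c_*\cK\cL$, where
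$$
\cL\zeta:=-x_n\Delta\zeta-\si\partial_n\zeta,\qquad\cK\zeta:=(-\Delta)^{-s}\big((x_n)_+^{-s}\zeta\big).
$$
The operator $\cL$ is symmetric with respect to $x_n^{-s}dx$ and preserves polynomials, so it preserves $\cS_0$.

\step1 We first treat $n=1$. For $a\in C_c^\infty(0,\infty)$ let $\tilde a(w)=\int a(\la)e^{\la w}d\la$. For $\nu>0$ and $x\ge0$, put
$$
Z_\nu[a](x):=\frac1{2\pi i}\int_{\operatorname{Re}w=1}\tilde a(w)w^{-\nu}e^{-x/w}\,dw=\sum_{j\ge0}\frac{(-x)^j}{j!\,\Gamma(j+\nu)}\int a(\la)\la^{j+\nu-1}d\la,
$$
where $\Gamma$ here is Euler's function. On the line of integration, $\tilde a$ decays rapidly and $\operatorname{Re}(1/w)=|w|^{-2}$. So $Z_\nu[a]$ is a Schwartz function on $[0,\infty)$. Moreover,
$$
\int_0^\infty x^{j-s}Z_\si[a]\,dx=\Gamma(j+\si)(-1)^ja^{(j)}(0)=0,
$$
and thus $Z_\si[a]\in\cS_0$.

The series shows that $\cL Z_\si[a]=Z_\si[\la a]$. Next, factor $(-\partial_x^2)^{-s}=J_-J_+$, where $J_+$ and $J_-$ are the fractional integrals of order $s$ from $-\infty$ and from $+\infty$. The series gives $J_+(x_+^{-s}Z_\si[a])=Z_1[\la^{-s}a]$ for $x>0$. Since $J_-e^{-x/w}=w^se^{-x/w}$, the integral gives $J_-Z_1[a]=Z_\si[a]$. Therefore
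\begin{equation}\label{eq:hankel}
\cA Z_\si[a]=c_*Z_\si[\la^\si a],
\end{equation}
and so $\pair{f(t),Z_\si[a]}=0$ for all $a$.

The function $F(w)=w^{-\si}\pair{f(t),e^{-x/w}}$ is holomorphic and polynomially bounded for $\operatorname{Re}w\ge1$. Thus it is the Laplace transform of a distribution $T$ supported in $[0,\infty)$, and $\pair{T,a}=\pair{f(t),Z_\si[a]}=0$. Hence $T$ is supported at the origin and $F$ is a polynomial. This means that $f(t)$ is $x^{-s}dx$ times a polynomial.

\step2 Let $n\ge2$ and $x=(x',x_n)$. We show that $f(t)$ is a polynomial in $x'$. For $\xi\in\R^{n-1}\setminus\{0\}$, set
$$
E_{j,\xi}=(|\xi|x_n)^je^{-|\xi|x_n+i\xi\cdot x'}.
$$
Then $|\xi|^{-1}\cL E_{j,\xi}=(2j+\si)E_{j,\xi}-j(j-1+\si)E_{j-1,\xi}$.

To compute $\cK E_{j,\xi}$, let $|\xi|=1$. The Fourier transform in $x_n$ of $(1-\partial_n^2)^{-s}((x_n)_+^{j-s}e^{-x_n})$ is
$$
\Gamma(j+\si)(1+i\tau)^{-j-1}(1-i\tau)^{-s}.
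$$
For $x_n>0$ we invert it by taking the residue at $\tau=i$. After scaling, we find
\begin{equation}\label{eq:laguerre}
\cK E_{j,\xi}=|\xi|^{-s}\sum_{l\le j}c_{jl}E_{l,\xi}\quad\text{for }x_n\ge0,\qquad c_{jj}=2^{-s}\Gamma(j+\si)/j!>0.
\end{equation}

For $a\in C_c^\infty(\R^{n-1}\setminus\{0\})$, let $\zeta_j[a]=\int a(\xi)E_{j,\xi}\,d\xi\in\cS_0$. Then $\cA\zeta_j[a]$ is a combination of the functions $\zeta_l[|\xi|^\si a]$ with $l\le j$, and the coefficient for $l=j$ is positive. By induction on $j$, we get $\pair{f(t),\zeta_j[a]}=0$ for all $j$ and $a$.

Suppose that $a$ is supported where $||\xi|-\rho|<\rho/4$, and that $|z-\rho|<\rho/4$. Expanding $e^{(|\xi|-z)x_n}$ in its power series, we obtain $\pair{f(t),\check a(x')e^{-zx_n}}=0$. By uniqueness for the Laplace transform, the Fourier transform of $f(t)$ in $x'$ is supported at $\xi=0$. Thus
$$
f(t)=\sum_{|\gamma|\le d}(x')^\gamma f_\gamma(t),
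$$
where the $f_\gamma(t)$ are measures on $[0,\infty)$ with polynomial growth, uniformly in $t$.

\step3 We claim that $\int(x_n)_+^{-s}q\,\cA\zeta=0$ for all $\zeta\in\cS_0$ and all polynomials $q$. It suffices to prove this with $\cK$ in place of $\cA$. The function $w=(x_n)_+^{-s}\cK\zeta$ decays rapidly. By the symmetry of $(-\Delta)^{-s}$, \eqref{eq:laguerre} and the vanishing moments of $\zeta$,
$$
\int wE_{j,\xi}=\int(x_n)_+^{-s}\zeta\,\cK E_{j,\xi}=O(|\xi|^N)\quad\text{as }\xi\to0,\text{ for every }N.
$$
Expanding the left-hand side in powers of $|\xi|$ gives $\int w\,x_n^j(ie\cdot x'-x_n)^m=0$ for all $j$, $m$ and all unit vectors $e$. These polynomials span all polynomials, and the claim follows.

We finish by downward induction on $m$. Suppose that $f_\gamma$ is $x_n^{-s}$ times a polynomial whenever $|\gamma|>m$. By the claim, these terms drop out of the equation. For $|\gamma|=m$, use the test function $\partial^\gamma\varphi(x')Z_\si[a](x_n)$, where $\varphi\in C_c^\infty(\R^{n-1})$ and $\int\varphi=1$. The operator $\cA$ commutes with $\partial_{x'}$, and integration in $x'$ turns it into the one-dimensional operator in \eqref{eq:hankel}. Hence Step 1 applies to $f_\gamma$, and $f_\gamma$ is also $x_n^{-s}$ times a polynomial.
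\end{proof}

\section{Schauder type estimates}\label{sec:schauder}

\subsection{One-sided flatness}

Fix $\la\in(0,1)$ and a noninteger $\mu>2$, and let $k=\lfloor\mu\rfloor$. Given $A\ge2$ and $\delta,r_0\in(0,1)$, we put
$$
r_i=2^{-i}r_0,\qquad S=\delta r_0^{2-\mu},\qquad\e_i=Sr_i^\mu.
$$

\begin{definition}\label{def:chain}
Let $w\ge0$ be continuous and $z\in\supp w$. A \emph{$j$-chain} for $w$ at $z$ is a sequence of polynomials $P_0,\dots,P_j$ of degree at most $k$ with the following properties.
\begin{enumerate}
\item At the point $z$, we have $\la\le P_0+|\D P_0|\le\la^{-1}$, $-\la^{-1}\le D^2P_0\le-\la$, and $|D^mP_0|\le\delta r_0^{2-m}$ for $m\ge3$.
\item $|P_i-P_{i-1}|\le A\e_{i-1}$ in $B_{r_{i-1}}(z)$ for $1\le i\le j$.
\item For $0\le i\le j$, we have $w\le(P_i)_+^\si$ in $B_{r_i}(z)$, so that $P_i(z)\ge0$, and
$$
\int_{B_{r_i}(z)}\big((P_i)_+^\si-w\big)\le\e_ir_i^n\big(r_i+P_i(z)\big)^{-s}.
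$$
\end{enumerate}
A \emph{$\Lambda$-model} is a polynomial $P$ of degree at most $k$ with $|P-P_j|\le\Lambda\e_j$ in $B_{r_j}(z)$.
\end{definition}

\begin{lemma}\label{lem:model}
Let $\delta$ and $r_0$ be small, depending on $n,\mu,\la,A$. Let $P$ be a $\Lambda$-model, where either $\Lambda=0$ or $j$ is large depending also on $\Lambda$. Then, in $B_{r_0}(z)$,
\begin{equation}\label{eq:adm}
\tfrac\la2\le|P|+|\D P|\le\tfrac2\la,\qquad-\tfrac2\la\le D^2P\le-\tfrac\la2,\qquad|D^mP|\le r_0^{2-m}\quad(m\ge3).
\end{equation}
Moreover, if $h=r_j+P_j(z)$ and $r_j\le\vr\le r_0$, then
\begin{equation}\label{eq:model}
w\le(P+CS\vr^\mu)_+^\si\ \text{ in }B_\vr(z),\qquad\int_{B_\vr(z)}|w-P_+^\si|\le CS\vr^{\mu+n}(\vr+h)^{-s},
\end{equation}
where $C=C(n,s,\mu,\la,A,\Lambda)$.
\end{lemma}

\begin{proof}
Since $k<\mu$, summation of (2) gives
$$
|D^m(P-P_i)(z)|\le C(A+\Lambda2^{-(j-i)(\mu-k)})Sr_i^{\mu-m},\qquad m\le k,\quad i\le j.
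$$
The case $i=0$ yields \eqref{eq:adm}. In general we get $|P-P_i|\le CSr_i^\mu$ in $B_{r_i}(z)$, and $r_i+P_i(z)\simeq r_i+h$.

Any polynomial $Q$ between $P$ and $P_i$ satisfies \eqref{eq:adm}. Hence
$$
\int_{B_\vr(z)}Q_+^{-s}\le C\vr^n(\vr+Q(z)_+)^{-s}.
$$
Indeed, either $|Q|\simeq|Q(z)|\ge\vr$ in this ball, or $|Q|\le C\vr$ there and some directional derivative of $Q$ is bounded below. Now \eqref{eq:model} follows from (3) and the mean value theorem.
\end{proof}

\subsection{Improvement of flatness}

\begin{proposition}\label{prop:improve}
There is $A=A(n,s,k,\la)$ such that the following holds if $\delta$ is as in Lemma~\ref{lem:model} and $r_0$ is small, depending on $n,s,\mu,\la,\delta$. Let $r_j\le r_0^{5/\si}$. Let $u$ be a solution such that, for every $t\in[t_0-r_j^{\si/2},t_0]$, we have $u(\cdot,t)\le\la^{-1}$ and $u(\cdot,t)$ has a $j$-chain at each point of its support. Then every $j$-chain for $u(\cdot,t_0)$ extends to a $(j+1)$-chain.
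\end{proposition}

\begin{proof}
The constant $A$ is specified in Step 1. We argue by contradiction and take a sequence of counterexamples with $r_0\to0$. We omit the index, and all limits are taken along subsequences. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence, uniformly on bounded time intervals, with all radii, test functions and $\Lambda$ fixed.

\step1 We rescale and choose a moving frame. Translate the center of the offending chain and the time $t_0$ to the origin, and put
$$
r=r_j,\quad h=r+P_j(0),\quad g=\frac rh,\quad L=\frac{r_0}r,\quad\e=\frac{\e_j}h=\delta r_0\,gL^{1-\mu}.
$$
Rescale $u$ by \eqref{eq:scale}, and rescale polynomials by $P\mapsto P(rx)/h$. The hypothesis then holds on a time interval of length at least $r^{-\si/2}\to\infty$.

By \eqref{eq:adm}, $P_j$ converges to an affine function $\ell$. If $g\to g_\infty$, then $\ell(0)=1-g_\infty$ and $|\D\ell|\simeq g_\infty$, with constants depending only on $\la$. Consider the map
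$$
\cM(w):=\Big(\int\chi\,x^\gamma w\,dx\Big)_{|\gamma|\le k}.
$$
For $\zeta\in C_c^\infty$, the integral $\int P_+^\si\zeta$ is a smooth function of the polynomial $P$ near $\ell$. To see this, use $P$ as a coordinate near $\{\ell=0\}$. The differential of $P\mapsto\cM(P_+^\si)$ at $\ell$ is the positive definite matrix $\si\int\chi x^{\gamma+\gamma'}\ell_+^{-s}$. So this map is a local diffeomorphism. From the maximum norm to the $L^\infty(B_1)$ norm, its inverse has a Lipschitz constant $A-1\ge1$ which depends only on $n,s,k,\la$. This defines $A$.

Define a curve $X(t)$ by $X(0)=0$ and $\dot X=V$, where
$$
V\cdot e\int\chi(x-X)u\,dx=\cB_{\chi(\cdot-X)e}(u,u)\quad\text{for all }e\in\R^n.
$$
Replace $u$ by $u(x+X(t),t)$, which is a solution with drift $V$. Let $m(t)=\int\chi u$, so that $m(0)\simeq1$. Fix $T_0>0$, and let $J\ni0$ be the maximal subinterval of $[-T_0,0]$ on which $m(0)/2<m(t)<2m(0)$. The curve is well defined on $J$.

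For $t\in J$, choose a point of $B_1\cap\supp u(\cdot,t)$ and a $j$-chain there. Let $h_t$ be the corresponding quantity $h$ from Lemma~\ref{lem:model}. The first inequality in \eqref{eq:model} gives $m(t)\le C(h_t/h)^\si$. The second gives $m(t)\ge c(h_t/h)^\si$ if $h_t\ge Cr$. Therefore $h_t\simeq h$.

From now on, a \emph{model} at time $t$ is a rescaled $\Lambda$-model for this chain. By Lemma~\ref{lem:model}, a model $P$ is concave in $B_{L/2}$ and satisfies
\begin{equation}\label{eq:P}
|P(0)|\le C,\qquad|D^iP|\le CgL^{1-i}\ \text{ in }B_{L/2}\quad(1\le i\le k).
\end{equation}
For $1\le R\le L/2$, it also satisfies
\begin{equation}\label{eq:uP}
u\le(P+C\e R^\mu)_+^\si\ \text{ in }B_R,\qquad\int_{B_R}|u-P_+^\si|\le C\e R^{\mu+n}(1+gR)^{-s}.
\end{equation}
The constants depend on $\Lambda$ but not on $T_0$.

\step2 We estimate the velocity. Fix $2\le R_0\le R/4$ and a model $P$. Let $G$, $b$ and $\cN_R[P]$ be as in \eqref{eq:N}. The set $E=\overline{B_{R_0}}\cap\{P\ge0\}$ is convex, and it contains a ball of fixed radius because $m(t)\simeq1$. We claim that
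\begin{gather}
\text{the oscillation of $b$ on $E\cup(\supp u\cap B_{R_0})$ is $o(1)$, and $\D b=o(1)$ in $E$},\label{eq:osc}\\
|D^{k+1}\cN_R[P]|\le C(R_0,\Lambda)\,\e R^{\mu-k-1}+o(\e)\quad\text{in }E.\label{eq:DN}
\end{gather}

Write $b=b_1+b_2+b_3$, where
$$
b_1=K*(\chi_{L/2}P_+^\si),\quad b_2=K*((1-\chi_{L/2})u),\quad b_3=K*\big((\chi_{L/2}-\chi_R)(u-P_+^\si)\big).
$$
Let $m\ge1$. In the original variables, Lemma~\ref{lem:trans} at the scale $r_0$ and \eqref{eq:adm} bound the $m$-th derivatives of $b_1$ on $\{P\ge0\}$ by $Cr_0^{1-2\si-m}$. The same bound holds for $b_2$, since $u\le\la^{-1}$. The rescaling multiplies these derivatives by $r^{2\si-1+m}h^{-\si}\le r^{\si-1+m}$, and $r^\si\le r_0^5$. Hence, in $B_{L/8}$,
\begin{equation}\label{eq:b12}
|D^mb_1|\,1_{\{P\ge0\}}+|D^mb_2|\le Cr_0^3L^{1-m}.
\end{equation}
By \eqref{eq:uP}, in $\overline{B_{R/4}}$ we have
\begin{equation}\label{eq:b3}
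|D^mb_3|\le C\e\sum_{\vr}\vr^{\mu+1-2\si-m}(1+g\vr)^{-s},
\end{equation}
where the sum is over dyadic $\vr\in[R/2,L]$. Since $\mu>1+\si$, the right-hand side is at most $C\e g^{-s}L^{\mu-1-\si}\le Cr_0$.

By \eqref{eq:Cs} and \eqref{eq:P}, we also have $[b_1]_{C^s}\le C$. By \eqref{eq:uP} and \eqref{eq:adm}, the set $\supp u\cap B_{R_0}$ lies within distance $o(1)$ of $\{P\ge0\}$. These facts give \eqref{eq:osc}.

As $P$ has degree at most $k$, \eqref{eq:P} gives
$$
|D^{k+1}\cN_R[P]|\le C\Big(|D^{k+2}b|+g\sum_{m=2}^{k+1}L^{m-k-1}|D^mb|\Big)\quad\text{in }E.
$$
We have $L^{-1}=gh/r_0\le Cg/r_0$. So, by \eqref{eq:b12}, $b_1$ and $b_2$ contribute at most $Cr_0^2gL^{-k}=o(\e)$. For $b_3$, we use \eqref{eq:b3} with $g(1+g\vr)^{-s}\le\vr^{-s}$ and $L^{m-k-1}\le\vr^{m-k-1}$. Its contribution is at most $C\e\sum_\vr\vr^{\mu-k-1}$. This proves \eqref{eq:DN}.

\step3 We linearize the weak formulation. Write $u=G+F$, where $F=\chi_R(u-P_+^\si)$. The function $F$ is bounded and $\|F\|_{L^1}=O(\e)$. Therefore, for $Y\in C_c^\infty(B_{R_0};\R^n)$,
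$$
|\cB_Y(F,F)|\le C\iint|x-y|^{2s-n}|F(x)||F(y)|\,dx\,dy=o(\e).
$$
Expanding $\cB_Y(G+F,G+F)$, we obtain
\begin{equation}\label{eq:expand}
\cB_Y(u,u)-V\cdot\int uY=\int uY\cdot(b-V)-\int F\,K*(P_+^\si Y)+o(\e).
\end{equation}
By \eqref{eq:Cs}, the second integral on the right is $O(\e)$.

For $Y=\chi e$, the left-hand side of \eqref{eq:expand} vanishes. Together with \eqref{eq:osc}, this shows that $b-V=o(1)$ on $E\cup(\supp u\cap B_{R_0})$. Hence $\cN_R[P]=o(1)$ in $E$.

For $Y=\D\zeta$, the left-hand side is $\frac d{dt}\int u\zeta$, which is therefore $o(1)$. In particular $m(t)=m(0)+o(1)$, so $J=[-T_0,0]$. Moreover, $u(\cdot,t)\to\ell_+^\si$ weakly, uniformly on $J$. By \eqref{eq:P} and \eqref{eq:uP}, all models converge to $\ell$. It follows from \eqref{eq:Cs} that $K*(P_+^\si\D\zeta)\to\cA\zeta$ locally uniformly. After an integration by parts, \eqref{eq:expand} becomes
\begin{equation}\label{eq:lin}
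\frac d{dt}\int u\zeta=\si\int P_+^{-s}\cN_R[P]\,\zeta-\int\chi_R(u-P_+^\si)\cA\zeta+o(\e),\qquad\zeta\in C_c^\infty(B_{R_0}).
\end{equation}

Let $\psi(\cdot,t)$ be the polynomial of degree at most $k$ near $\ell$ which is defined by
$$
\cM(\psi_+^\si(\cdot,t))=\cM(u(\cdot,t)).
$$
It is $C^1$ in $t$. By \eqref{eq:uP}, it is a model with $\Lambda$ independent of $T_0$. By Definition~\ref{def:chain}(3),
\begin{equation}\label{eq:psi0}
|\psi(\cdot,0)-P_j|\le(A-1)\e\quad\text{in }B_1.
\end{equation}
We claim that every model $P$ satisfies
\begin{equation}\label{eq:psit}
\cN_R[P]-\partial_t\psi=O(\e)\quad\text{in }E.
\end{equation}
Indeed, by \eqref{eq:DN} we have $\cN_R[P]=Q+O(\e)$ in $E$, where $Q=o(1)$ is a polynomial of degree at most $k$. Take $\zeta=\chi x^\gamma$ in \eqref{eq:lin}. The left-hand side is $\si\int\psi_+^{-s}\partial_t\psi\,\zeta$. Since $P-\psi=O(\e)$, the smooth dependence noted in Step 1 gives $\int(P_+^{-s}-\psi_+^{-s})Q\zeta=O(\e)$. Thus
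$$
\int\psi_+^{-s}(\partial_t\psi-Q)\chi x^\gamma=O(\e)\quad\text{for }|\gamma|\le k.
$$
Hence $\partial_t\psi-Q=O(\e)$, and \eqref{eq:psit} follows.

\step4 We show that $f:=(u-\psi_+^\si)/\e$ tends weakly to zero. Taking $P=\psi$ in \eqref{eq:lin}, we get
\begin{equation}\label{eq:f}
\frac d{dt}\int f\zeta=\frac\si\e\int\psi_+^{-s}\big(\cN_R[\psi]-\partial_t\psi\big)\zeta-\int\chi_Rf\cA\zeta+o(1).
\end{equation}
By \eqref{eq:uP} and \eqref{eq:psit}, $f(t)$ is bounded in $L^1_{\rm loc}$ and the right-hand side of \eqref{eq:f} is bounded. So $f(t)$ converges weakly to a measure $f_\infty(t)$ on $\{\ell\ge0\}$, locally uniformly in $t\le0$. The limit satisfies
\begin{equation}\label{eq:growth}
|f_\infty(t)|(B_R)\le CR^{\mu+n}(1+g_\infty R)^{-s}\quad(R\ge1),\qquad\cM(f_\infty(t))=0.
\end{equation}

Suppose that $\int\ell_+^{-s}q\zeta=0$ for all $q$ of degree at most $k+1$. By \eqref{eq:DN} and \eqref{eq:psit}, the function $(\cN_R[\psi]-\partial_t\psi)/\e$ is a bounded polynomial of degree at most $k$, up to an error $C(R_0)R^{\mu-k-1}+o(1)$. The polynomial does not contribute to the limit of \eqref{eq:f}. We integrate \eqref{eq:f} in time, pass to the limit, and then let $R\to\infty$, using \eqref{eq:decay} and \eqref{eq:growth}. The result is
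$$
\frac d{dt}\pair{f_\infty,\zeta}=-\pair{f_\infty,\cA\zeta}.
$$

A function in $\cS_0$ is a limit of such $\zeta$ in the Schwartz topology: cut it off, and correct finitely many moments with the functions $\chi x^\gamma$. By \eqref{eq:decay}, the equation extends to $\cS_0$. Proposition~\ref{prop:liou} now gives $f_\infty(t)=q_t\ell_+^{-s}$. The first part of \eqref{eq:growth} forces $\deg q_t\le k$, and then the second part forces $q_t=0$.

\step5 We turn weak convergence into a pointwise upper bound. Fix $\nu>0$. We claim that, far along the sequence,
\begin{equation}\label{eq:upper}
u(\cdot,0)\le(\psi(\cdot,0)+\nu\e)_+^\si\quad\text{in }B_1.
\end{equation}
Otherwise there are points $x_*\in B_1$ such that $u>0$ and $v-\psi\ge\nu\e$ at $(x_*,0)$. By \eqref{eq:uP}, we have $v-\psi\le C_1\e$ on $\Sigma=\{u>0\}\cap(\overline{B_8}\times[-1,0])$. Let
$$
\Psi=\psi+\e\big(m_*+C_1|x-x_*|^2+C_1t^2\big),
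$$
where $m_*\in[\nu,C_1]$ is chosen so that $\sup_\Sigma(v-\Psi)=0$.

Since $k\ge2$, the polynomial $\Psi(\cdot,t)$ is a model, and in particular it is concave. So Lemma~\ref{lem:touch} applies with $R=8$. At the resulting point $(x_0,t')$, \eqref{eq:psit} gives
$$
\int\Gamma\chi_8\,\frac{\Psi_+^\si-u}\e\,dy\le C.
$$
Let $x_0\to\bar x$, so that $\ell(\bar x)\ge0$. Away from $\bar x$, the kernel $\Gamma$ converges locally uniformly to $(\ell(\bar x)+\ell(y))|y-\bar x|^{-n-2\si}$. By Step 4,
$$
\frac{\Psi_+^\si-u}\e\ge\frac{(\psi+\nu\e)_+^\si-\psi_+^\si}\e-f\rightharpoonup\si\nu\,\ell_+^{-s}.
$$
The integrand above is nonnegative, so we may replace $\chi_8$ by any smaller nonnegative cutoff vanishing near $\bar x$ and pass to the limit. We conclude that
$$
\si\nu\int_{B_1(\bar x)}\frac{\ell_+^\si(y)}{|y-\bar x|^{n+2\si}}\,dy\le C.
$$
This integral diverges, both when $\ell(\bar x)>0$ and when $\ell(\bar x)=0$. Thus \eqref{eq:upper} holds.

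Finally, put $P_{j+1}=\psi(\cdot,0)+\nu\e$. By \eqref{eq:upper} and the definition of $\psi$,
$$
\int_{B_{1/2}}\big((P_{j+1})_+^\si-u\big)\le\int\chi\big((\psi+\nu\e)_+^\si-\psi_+^\si\big)\le C\nu\e.
$$
For small $\nu$, this estimate, \eqref{eq:upper} and \eqref{eq:psi0} are conditions (2) and (3) of Definition~\ref{def:chain} for $i=j+1$, in the rescaled variables. So the chain extends, which is a contradiction.
\end{proof}

\subsection{From flatness to regularity}

\begin{lemma}\label{lem:whitney}
Let $r_0$ be small, and let $w\ge0$ be continuous and compactly supported. Suppose that $w$ has an infinite chain at every $z\in\supp w$. Then there are $\Phi\in C^\mu(\R^n)$ and $\vr_0>0$ such that, for every $z\in\supp w$, we have $w=\Phi_+^\si$ in $B_{\vr_0}(z)$ and the Taylor polynomial of $\Phi$ at $z$ is the limit of the chain. The quantities $\|\Phi\|_{C^\mu}$ and $\vr_0$ are controlled by $n,s,\mu,\la,\delta,r_0$.
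\end{lemma}

\begin{proof}
The limit $P_z$ of the chain at $z$ satisfies \eqref{eq:adm}. It also satisfies \eqref{eq:model} for all $\vr\le r_0$, with $h=P_z(z)$. Letting $\vr\to0$, we see that $h=w(z)^{1/\si}$.

Let $y,z\in\supp w$ and $\vr=|y-z|\le r_0/2$. By \eqref{eq:model}, we have $\vr+P_y(y)\simeq\vr+h$ and
$$
\int_{B_\vr(z)}\big|(P_y)_+^\si-(P_z)_+^\si\big|\le CS\vr^{\mu+n}(\vr+h)^{-s}.
$$
By \eqref{eq:adm}, $P_z\simeq\vr+h$ in some ball of radius $c\vr$ contained in $B_\vr(z)$. Since $S\vr^\mu\le r_0\vr$, Chebyshev's inequality gives $|P_y-P_z|\le CS\vr^\mu$ on half of that ball. By the Remez inequality for polynomials, the same bound holds in $B_\vr(z)$. Whitney's extension theorem \cite[Ch.~VI]{Ste70} now provides $\Phi$.

The set $\{w>0\}=\supp w\cap\{\Phi>0\}$ is both open and closed in $\{\Phi>0\}$. For small $\vr_0$, the function $\Phi$ is concave in $B_{\vr_0}(z)$. So $\{\Phi>0\}\cap B_{\vr_0}(z)$ is connected, and it meets $\{w>0\}$. Hence $w=\Phi_+^\si$ in this ball.
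\end{proof}

\section{Higher order regularity of the free boundary}\label{sec:HO}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:scale}, we may assume that $H_M=1$ and $t_1=1$. By Theorem~\ref{thm:comp}, for every $T\ge1$ the solution $T^{n/(n+2\si)}u(T^{1/(n+2\si)}x,Tt)$ satisfies
\begin{equation}\label{eq:start}
u\le U_{1+\e'},\qquad\int(U_{1+\e'}-u)\,dx\le C\e'\quad\text{for }t\ge1,\qquad\text{where }\e'=\e_*T^{-\kappa}.
\end{equation}
So it suffices to prove estimates for $2\le t\le3$ under the assumption \eqref{eq:start}. Given $r_0$, we denote by $j_0$ the first index with $r_{j_0}\le r_0^{5/\si}$.

\step1 We begin with $\mu=5/2$. Choose $\la=\la(n,s)$ so that $\phi_{1+\e'}(\cdot,t)$ satisfies Definition~\ref{def:chain}(1) wherever it is nonnegative, and $u\le\la^{-1}$, for $1\le t\le3$. Fix $A$, $\delta$ and $r_0$ as in Section~\ref{sec:schauder}, with $\sum_jr_j^{\si/2}\le1/2$.

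If $\e_*$ is small, \eqref{eq:start} shows that $P_0=\dots=P_{j_0}=\phi_{1+\e'}(\cdot,t)$ is a $j_0$-chain at every point of $\supp u(\cdot,t)$. By Proposition~\ref{prop:improve} and induction on $j$, these chains extend to infinite chains for $3/2\le t\le3$. Lemma~\ref{lem:whitney} gives a uniform $C^{5/2}$ bound for $v(\cdot,t)$ on $\overline{\Omega_t}$. On this set we also have
\begin{equation}\label{eq:jets}
\tfrac\la2\le v+|\D v|\le\tfrac2\la,\qquad-\tfrac2\la\le D^2v\le-\tfrac\la2,\qquad|\D v-\D\phi_{1+\e'}|\le Cr_0.
\end{equation}

Thus each component of $\Omega_t$ has a $C^2$ boundary and is locally convex, hence convex. It contains a maximum point $z$ of $v$. By \eqref{eq:jets}, $|z|\le Cr_0$ and $v(z)\ge\la/2$. So the component contains $B_{\la^2/4}(z)$, which contains the origin if $r_0$ was chosen small. There is therefore only one component, and (2) is proved.

\step2 We raise the exponent. Suppose that the conclusion of Lemma~\ref{lem:whitney} holds uniformly for $t\in[t',3]$, with a noninteger exponent $\mu'\ge5/2$. Let $\mu\in(\mu',\mu'+\si/10]$ be a noninteger. We use Section~\ref{sec:schauder} with this $\mu$, with $\la/4$ in place of $\la$, and with new parameters $A,\delta,r_0$.

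Let $T_z$ be the Taylor polynomial of $\Phi$ of degree $\lfloor\mu'\rfloor$ at $z\in\overline{\Omega_t}$. Then $|\Phi-T_z|\le Cr_i^{\mu'}$ in $B_{r_i}(z)$. For $i\le j_0$,
$$
\frac{r_i^{\mu'}}{\e_i}=\delta^{-1}r_0^{\mu-2}r_i^{\mu'-\mu}\le C\delta^{-1}r_0^{\mu-5/2}\to0\quad\text{as }r_0\to0.
$$
Hence, for a small fixed $\nu>0$ and all small $r_0$, the polynomials $P_i=T_z+\nu\e_i$ form a $j_0$-chain. Here condition (1) follows from \eqref{eq:jets}.

Proposition~\ref{prop:improve} and Lemma~\ref{lem:whitney} now give the conclusion with the exponent $\mu$ on $[t'+\sum_jr_j^{\si/2},3]$. The loss of time is as small as we please. Iterating, we obtain
\begin{equation}\label{eq:Cm}
\|v(\cdot,t)\|_{C^m(\overline{\Omega_t})}\le C(n,s,m)\qquad\text{for all }m\text{ and }2\le t\le3.
\end{equation}
By \eqref{eq:jets}, the domains $\Omega_t$ are uniformly smooth. By \eqref{eq:start}, $\|v-\phi_1\|_{L^1(\Omega_t)}\le C\e'$. Interpolation with \eqref{eq:Cm} gives $\|v-\phi_1\|_{C^m(\overline{\Omega_t})}\le C_m(\e')^{1/2}$, which is (3).

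\step3 It remains to prove regularity in time. By \eqref{eq:Cs}, the velocity $K*u$ is continuous. By Lemma~\ref{lem:trans}, it is smooth on $\overline{\Omega_t}$, with uniform bounds. Extend it from $\overline{\Omega_t}$ along rays from the origin by Seeley's formula. This gives a field $\bar b$ which is continuous in $t$ and has bounded derivatives of all orders in $x$.

By \eqref{eq:weak}, $u$ solves the linear equation $\partial_tu+\div(u\bar b)=0$. Fix a time $t_*$, and let $\Theta_t$ be the flow of $\bar b$ with $\Theta_{t_*}=\mathrm{id}$. Then $u(\cdot,t)$ is the push-forward of $u(\cdot,t_*)$ by $\Theta_t$. For $x\in\overline{\Omega_{t_*}}$, this means that
\begin{gather}
v(\Theta_t(x),t)=v(x,t_*)\big(\det D\Theta_t(x)\big)^{-1/\si},\label{eq:push}\\
\partial_t\Theta_t(x)=\pv\int K\big(A_t(x,y)(x-y)\big)\,u(y,t_*)\,dy,\label{eq:flow}
\end{gather}
where $A_t(x,y)=\int_0^1D\Theta_t(y+\tau(x-y))\,d\tau$ is invertible for $t$ near $t_*$.

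The map $t\mapsto\Theta_t$ is continuous with values in $C^\infty(\overline{\Omega_{t_*}})$. Suppose that it is of class $C^m$. Then so is the kernel $K(A_t(x,y)z)$, after a fixed linear extension of $\Theta_t$ beyond $\overline{\Omega_{t_*}}$. The operator in Lemma~\ref{lem:trans} is linear and continuous in the kernel. So \eqref{eq:flow} shows that $t\mapsto\Theta_t$ is of class $C^{m+1}$. Hence $\Theta$ is smooth in $(x,t)$, and \eqref{eq:push} yields (1).
\end{proof}

\appendix

\section{Weak solutions in the positivity set}\label{app}

We prove Lemma~\ref{lem:visc}. The gain of H\"older regularity below follows the approach to equations with drift and fractional diffusion in \cite{CW08,Sil12}. Let $K_r=(1-\chi_r)K$.

\begin{lemma}\label{lem:comm}
Let $w$ be bounded with compact support, and let $w\in C^\alpha(B_\vr(z))$ with $0<\alpha<\min\{1,2\si\}$. Let $\zeta(x)=r^{-n}\Xi((x-z)/r)$, where $\Xi$ is a Schwartz function and $r<\vr$. Then
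$$
\cB_{\D\zeta}(w,w)=-c_*w(z)\int w(-\Delta)^\si\zeta+(K_r*w)(z)\cdot\int w\D\zeta+O(r^{2\alpha-2\si}).
$$
The constant in the error is a Schwartz seminorm of $\Xi$ times a quantity depending only on $n,s,\alpha,\vr$ and the above bounds for $w$.
\end{lemma}

\begin{proof}
Truncate $K$ symmetrically near the origin, so that $\cB_{\D\zeta}(w,w)=\int w\D\zeta\cdot K*w$. The truncation is removed at the end. Write the first factor as $w(z)+f$, where $|f|\le C|x-z|^\alpha$. The constant $w(z)$ produces the first term.

In the remaining part, split $K=K_r+\chi_rK$. The kernel $\D K_r$ is integrable with mean zero. So $|\D K_r*w|\le Cr^{\alpha-2\si}$ in $B_{\vr/2}(z)$, while $|\D K_r*w|\le Cr^{-2\si}$ everywhere. Hence $\int f\D\zeta\cdot K_r*w$ equals the second term up to $O(r^{2\alpha-2\si})$. Finally, by oddness,
$$
\int f\D\zeta\cdot(\chi_rK)*w=\frac12\iint(\D\zeta(x)-\D\zeta(y))\cdot(\chi_rK)(x-y)f(x)f(y)\,dx\,dy,
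$$
which is also $O(r^{2\alpha-2\si})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:visc}]
We may assume that $V=0$.

\step1 We show that $u(\cdot,t)\in C^\alpha$ for some $\alpha>\si$, uniformly near $(x_0,t_0)$. Suppose that this is known for some $\alpha\le\si$. Let $\Xi$ be a Schwartz function whose Fourier transform is supported in an annulus. Let $(x_1,t_1)$ be close to $(x_0,t_0)$, and let $r$ be small.

Solve $\dot X=(K_r*u)(X,t)$ with $X(t_1)=x_1$ on the interval $[t_1-r^\si,t_1]$. Since $|\dot X|\le C(1+r^{1-2\si})|\log r|$, the curve stays close to $x_1$. In particular, $a(t):=u(X(t),t)\ge c>0$. Put
$$
\zeta(x,t)=r^{-n}\Xi_t\Big(\frac{x-X(t)}r\Big),\qquad\widehat{\Xi_t}(\xi)=\exp\Big(-c_*\frac{|\xi|^{2\si}}{r^{2\si}}\int_t^{t_1}a\Big)\widehat\Xi(\xi).
$$
Then $\partial_t\zeta=c_*a(-\Delta)^\si\zeta-\dot X\cdot\D\zeta$, and the seminorms of $\Xi_t$ are $O(e^{-c(t_1-t)/r^{2\si}})$. By \eqref{eq:weak} and Lemma~\ref{lem:comm},
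$$
\Big|\frac d{dt}\int u\zeta\Big|\le Cr^{2\alpha-2\si}e^{-c(t_1-t)/r^{2\si}}.
$$
Integrating in time, we get
$$
\Big|\int u(x,t_1)\,r^{-n}\Xi\Big(\frac{x-x_1}r\Big)dx\Big|\le Cr^{2\alpha}.
$$
By the Littlewood--Paley characterization of H\"older spaces, $u(\cdot,t)\in C^{\alpha'}$ in a smaller neighborhood for every $\alpha'<\min\{1,2\alpha\}$. Finitely many steps give the claim.

\step2 Fix such an $\alpha\in(\si,\min\{1,2\si\})$. Let $u_r$ be the mollification of $u$ in $x$ by a radial kernel at the scale $r$. By Lemma~\ref{lem:comm}, near $(x_0,t_0)$ we have
$$
\partial_tu_r=-c_*u\,(-\Delta)^\si u_r-(K_r*u)\cdot\D u_r+o(1).
$$
In the same neighborhood,
\begin{gather*}
|u-u_r|\le Cr^\alpha,\qquad|(-\Delta)^\si u_r|\le Cr^{\alpha-2\si},\\
|\D u_r|\le Cr^{\alpha-1},\qquad|K_r*u-K*u_r|\le Cr^{1+\alpha-2\si}.
\end{gather*}
Since $\alpha>\si$, it follows that $\partial_tu_r=I[\si u_r,\D u_r;u_r]+o(1)$ uniformly there.

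Let $w_\eta=w+\eta(|x-x_0|^4+(t-t_0)^2)$ with $\eta>0$. As $r\to0$, the maximum points of $u_r-w_\eta$ in $\overline{B_\vr(x_0)}\times[t',t_0]$ converge to $(x_0,t_0)$. At these points, $\D u_r=\D w_\eta$ and $\partial_tu_r\ge\partial_tw_\eta$. For $\vr'<\vr$ and small $r$, the kernel in \eqref{eq:I} is positive in $B_{\vr'}$. So we may replace $u_r$ by $w_\eta$ in the first integral of \eqref{eq:I}. Letting $r\to0$, then $\eta\to0$ and $\vr'\to\vr$, we obtain the lemma.
\end{proof}

\end{document}
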